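\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dist}{dist}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}~}

\begin{document}

\title{Many arc-disjoint cycles, short cycles, and high minimum degree subgraphs in Eulerian digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\nu(G)$ be the largest number of arc-disjoint cycles in a digraph $G$. Every feedback arc set of $G$ has at least $\nu(G)$ arcs. Huang, Ma, Shapira, Sudakov and Yuster proved that every feedback arc set of an Eulerian digraph with $n$ vertices and $m$ arcs has size at least $m^2/2n^2+m/2n$. We show that in fact $\nu(G)\ge m^2/2n^2+m/2n$ for all $m$, once $n$ exceeds an absolute constant. This is optimal whenever $n$ divides $m$. It proves, for all large $k$, the conjecture of Alon, McDiarmid and Molloy that a $k$-regular digraph has $\binom{k+1}{2}$ arc-disjoint cycles. For fractional packings we obtain the same bound for every $n$, and deduce that an Eulerian digraph has a cycle of length at most $2n^2/(m+n)$.
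\end{abstract}

\section{Introduction}

There are two standard ways to measure how far a digraph $G$ is from being acyclic. One is the minimum size $\beta(G)$ of a {\em feedback arc set}, that is, a set of arcs meeting every cycle. The other is the maximum number $\nu(G)$ of arc-disjoint cycles. Clearly $\nu(G)\le\beta(G)$. Both vanish on transitive tournaments, so density alone says nothing about them. The situation is different for {\em Eulerian} digraphs, where each vertex $v$ has the same in-degree and out-degree $d(v)$. Our digraphs have no loops or parallel arcs and need not be connected. They may contain $2$-cycles, and those which do not are called {\em oriented}. All cycles, paths and trails are directed.

Huang, Ma, Shapira, Sudakov and Yuster \cite{HMSSY} proved that an Eulerian digraph with $n$ vertices and $m$ arcs satisfies
\begin{equation}\label{e:old}
\beta(G)\ge m^2/2n^2+m/2n .
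\end{equation}
When $n$ divides $m$, equality holds for the digraph on $\mathbb Z_n$ with arcs $(i,i+j)$, $1\le j\le m/n$. For arc-disjoint cycles their argument gives $\nu(G)\ge m^2/24n^2$. One cannot simply replace $\beta$ by $\nu$ in \eqref{e:old}. The two parameters agree for a wide class of Eulerian digraphs but not for all of them \cite{Sey}, and the general bound $\beta=O(\nu^4)$ for Eulerian digraphs was obtained only recently \cite{GSS}. Our main result is that the replacement is nevertheless valid, with at most finitely many exceptions.

\begin{theorem}\label{t:main}
There is an absolute constant $n_0$ such that every Eulerian digraph $G$ with $n\ge n_0$ vertices and $m$ arcs has $\nu(G)\ge m^2/2n^2+m/2n$.
\end{theorem}

By the example above, this is tight whenever $n$ divides $m$.

For regular digraphs the question is older. In 1996, Alon, McDiarmid and Molloy \cite{AMM} conjectured that every $k$-regular digraph has $\binom{k+1}2$ arc-disjoint cycles. They proved this for $k\le3$, and found $\Omega(k^2)$ cycles in general. Better constants follow by repeatedly deleting vertex-disjoint cycles, using the results of Alon \cite{Alon} and Buci\'c \cite{Bucic} on the Bermond--Thomassen conjecture \cite{BT}. Bang-Jensen, Wang and Wang \cite{BWW} recently gave an asymptotic bound for that conjecture, by way of fractional packings. However, even the full Bermond--Thomassen conjecture would yield only about $k^2/4$ cycles in this manner. Theorem \ref{t:main} gives the exact value.

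\begin{corollary}
The Alon--McDiarmid--Molloy conjecture holds for all digraphs with at least $n_0$ vertices. In particular, it holds for every $k\ge n_0$.
\end{corollary}

Our starting point is a fractional result which has no restriction on $n$. Let $\nu^*(G)$ be the largest total weight of a nonnegative weighting of the cycles in which every arc carries weight at most $1$. Then $\nu\le\nu^*\le\beta$, so the following also contains \eqref{e:old}.

\begin{theorem}\label{t:frac}
Every Eulerian digraph $G$ with $n$ vertices and $m$ arcs has
$$\nu^*(G)\ge\frac1n\sum_v\binom{d(v)+1}{2}\ge \frac{m^2}{2n^2}+\frac m{2n}.$$
\end{theorem}

In \cite{HMSSY}, inequality \eqref{e:old} was used to show that the {\em girth} $g(G)$, the length of a shortest cycle, is at most $6n^2/m$, and to find an Eulerian subgraph of minimum degree at least $m^2/24n^3$. We improve both estimates.

\begin{corollary}\label{c:girth}
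Every Eulerian digraph $G$ with $n$ vertices and $m>0$ arcs has $g(G)\le 2n^2/(m+n)$. If $n\ge n_0$, it also has an Eulerian subgraph with minimum degree at least $m^2/2n^3$.
\end{corollary}

In Section 2 we prove Theorem \ref{t:frac}, with some information about digraphs for which it is nearly tight. Section 3 develops tools for rerouting trails, and Section 4 uses them to prove Theorem \ref{t:main}. The last section gives two further applications and describes what remains open.

\section{Fractional packings and short cycles}

For an Eulerian digraph $G$ with $n$ vertices and $m$ arcs, we write
$$d=\frac mn,\qquad B=B(G)=\frac{d(d+1)}2,\qquad \Psi=\sum_v\binom{d(v)+1}2 .$$
Thus $B$ is the bound we aim for, and $\Psi\ge nB$ by convexity. We write $uv$ for the ordered pair $(u,v)$, and $u\to v$ if it is an arc. We use the following two results.

\begin{theorem}[Fox, Keevash and Sudakov \cite{FKS}]\label{t:FKS}
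There is an absolute constant $K$ such that a digraph with girth at least $r\ge4$ and with $\gamma$ nonadjacent pairs of vertices has $\beta\le K\gamma/r^2$.
\end{theorem}

\begin{theorem}[Nutov and Yuster \cite{NY}]\label{t:NY}
Oriented graphs on $n$ vertices satisfy $\nu^*-\nu=o(n^2)$.
\end{theorem}

An {\em out-corner} is a pair of arcs with a common tail, and an {\em in-corner} is a pair with a common head. A corner is {\em open} if its two other vertices are nonadjacent. An Eulerian digraph has $\Psi-m$ corners of each kind. Theorem \ref{t:frac} is part (i) of the next lemma.

\begin{lemma}\label{l:frac}
Let $G$ be Eulerian and put $\Delta=n\nu^*(G)-\Psi$. Then:
\begin{itemize}
\item[(i)] $\Delta\ge0$;
\item[(ii)] $G$ has at most $\Delta$ open in-corners and at most $\Delta$ open out-corners;
\item[(iii)] if $G$ is oriented and $r\ge4$, then $\beta(G)\le\nu^*(G)+2d+2r\Delta/n+Kn^2/r^2$.
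\end{itemize}
\end{lemma}

\begin{proof}
By linear programming duality there are arc lengths $\ell\ge0$ of total $\nu^*$ such that every cycle has length at least $1$. Let $\rho(x,y)$ be the minimum of $1$ and the $\ell$-distance from $x$ to $y$. Then $\rho$ satisfies the triangle inequality, $\rho\le\ell$ on arcs, and $\rho(x,y)+\rho(y,x)\ge1$ for $x\ne y$. Put $a(x,y)=(\rho(x,y)-\rho(y,x))/2$. For an arc $uv$ and a vertex $w$, define
$$t(uv;w)=\ell(uv)+a(v,w)-a(u,w).$$
This is the average of $\ell(uv)+\rho(v,w)-\rho(u,w)$ and $\ell(uv)+\rho(w,u)-\rho(w,v)$, so it is nonnegative. For fixed $w$, the functions $t(\cdot\,;w)$ and $\ell$ have the same sum over any Eulerian subgraph. In particular, all the terms $t(uv;w)$ add up to $n\nu^*$.

Let $b(uv)=\ell(uv)-a(u,v)\ge(\rho(u,v)+\rho(v,u))/2\ge1/2$. For every arc, out-corner and in-corner, respectively, we have
\begin{align*}
t(uv;u)+t(uv;v)&=2b(uv)\ge1,\\
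t(uv;w)+t(uw;v)&=b(uv)+b(uw)\ge1,\\
t(uv;w)+t(wv;u)&=b(uv)+b(wv)\ge1.
\end{align*}
The $\Psi$ inequalities of the first two kinds involve disjoint pairs of terms. This proves (i). It also shows that the terms $t(uv;w)$ with $w\notin\{u,v\}$ and $u\not\to w$ sum to at most $\Delta$. Each open in-corner contributes at least $1$ to this sum. Symmetrically, the terms with $w\notin\{u,v\}$ and $w\not\to v$ sum to at most $\Delta$, and (ii) follows.

For (iii), fix $w$. Delete the arcs at $w$, the arcs $uv$ with $u\to w\to v$, and all other arcs with $t(uv;w)\ge1/r$. What remains has girth more than $r$. Summed over $w$, the three groups have sizes $2m$, at most $\Psi\le n\nu^*$, and at most $2r\Delta$. Choose the best $w$ and apply Theorem \ref{t:FKS}.
\end{proof}

Since $g(G)\nu^*(G)\le m$, we obtain the girth bound of Corollary \ref{c:girth}. Note also that
\begin{equation}\label{e:drop}
\text{deleting $l$ arcs decreases $B$ by } l(2m+n-l)/2n^2 .
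\end{equation}
For a shortest cycle this is at most $2$. Hence, by induction, every Eulerian digraph satisfies
\begin{equation}\label{e:half}
\nu(G)\ge B(G)/2 .
\end{equation}

\section{Rerouting trails}

Every nonempty closed trail contains a cycle, so it is enough to find many arc-disjoint closed trails. We begin with a version of the classical splitting-off operation which avoids parallel arcs.

\begin{lemma}\label{l:split}
Let $G$ be Eulerian, and let $U$ be a vertex set left by $b$ arcs. There is an Eulerian digraph $H$ on $U$ with $\nu(H)\le\nu(G)$ and $e(G[U])\le e(H)\le e(G[U])+b$, which contains all but at most $b$ arcs of $G[U]$.
\end{lemma}

\begin{proof}
Decompose $G$ into cycles, discard those missing $U$, and replace each excursion outside $U$ by one arc. This gives an Eulerian multidigraph consisting of $G[U]$ and $b$ new arcs. Let $s$ count the ordered pairs of distinct vertices which carry an arc, and call such a pair {\em heavy} if it carries at least two. Apply the following operations as long as possible:
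\begin{itemize}
\item delete a loop;
\item delete one copy of each arc in a cycle of heavy pairs;
\item replace arcs $xy,yz$ by $xz$, if $x\ne z$, the arc $xz$ is absent, and $xy$ or $yz$ is heavy.
\end{itemize}
Each operation lowers the number of arcs and empties at most one pair of distinct vertices. It neither increases $\nu$ nor decreases $s$. So there are at most $b$ operations, and it suffices to show that no heavy pair survives.

At the end, a heavy pair $uv$ satisfies $N^+(v)\cup\{v\}\subseteq N^+(u)\cup\{u\}$. Thus $|N^+(v)|\le|N^+(u)|$, and symmetrically $|N^-(u)|\le|N^-(v)|$. Suppose there is a heavy pair, and take a maximal path of heavy pairs, from $x$ to $y$. No heavy pair enters $x$ or leaves $y$, so we reach the contradiction
\[ d(x)=|N^-(x)|\le|N^-(y)|<d(y)=|N^+(y)|\le|N^+(x)|<d(x).\qedhere\]
\end{proof}

Consider arc-disjoint nonempty trails $W_1,\dots,W_c$, which we call {\em wires}. A {\em switch} consists of a vertex $v$, a set $X\subseteq[c]$, and for each $i\in X$ a visit of $W_i$ to $v$ which is not the start of $W_i$. Suppose we have a sequence of switches with sets $X_1,\dots,X_r$, and each wire meets its switches in this order. We say that they {\em realize} the permutations in $\Sym(X_1)\cdots\Sym(X_r)$, composed from left to right. If $\pi$ is realized, then exchanging continuations at the switches rearranges the wires into $c$ arc-disjoint trails, of which the $i$th begins with the first arc of $W_i$ and ends at the end of $W_{\pi(i)}$.

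\begin{lemma}\label{l:switch}
If an Eulerian digraph $G$ has $c$ wires with switches realizing every permutation of $[c]$, then $\nu(G)\ge c$.
\end{lemma}

\begin{proof}
Replace each wire by a single arc and decompose the resulting Eulerian multidigraph into closed trails. This gives a permutation $\sigma$ and arc-disjoint, possibly empty, {\em return trails} outside the wires, from the end of each $W_j$ to the start of $W_{\sigma(j)}$. Realizing $\sigma^{-1}$ produces $c$ closed trails.
\end{proof}

We construct wires greedily. A {\em request} is a sequence $(x,Q_1,\dots,Q_j,y)$, $j\ge1$, where $x,y$ are vertices, called its {\em ends}, and the $Q_i$ are vertex sets with $Q_1\subseteq N^+(x)$ and $Q_j\subseteq N^-(y)$. It is {\em served} by a trail $xq_1\dots q_jy$ with $q_i\in Q_i$.

\begin{lemma}\label{l:link}
For all $\alpha>0$ and $l\ge1$ there is $\mu>0$ such that the following holds for large $h$. Suppose we have at most $\mu h^2$ requests, and each vertex is an end of at most $\alpha h/10$ of them. Suppose that in each request $j\le l$, every $Q_i$ has size at least $\alpha h$, and all but at most $\mu h^2$ pairs in each $Q_i\times Q_{i+1}$ are arcs. Then the requests can be served by arc-disjoint trails, with each vertex used internally at most $\alpha h/10$ times.
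\end{lemma}

\begin{proof}
Treat the requests one at a time. From each $Q_i$ discard $x$, $y$ and the vertices already used internally $\lfloor\alpha h/10\rfloor$ times. There are at most $20l\mu h/\alpha\le\alpha h/20$ of the latter if $\mu$ is small. Discard also the at most $\alpha h/5$ vertices of $Q_1$ whose arc from $x$ has been used, and do the same for $Q_j$ and $y$. Each set retains at least $\alpha h/2$ vertices. Choose the $q_i$ from these independently and uniformly. The probability that two coincide, or that a consecutive pair is not an unused arc, is at most $2l^2/\alpha h+4l(l+2)\mu/\alpha^2<1$.
\end{proof}

The next lemma is the main tool. It says that a long dense passage through the digraph can realize every permutation of the trails crossing it. One ingredient is the Slepian--Duguid theorem on three-stage switching networks, a consequence of K\H{o}nig's edge-coloring theorem (see \cite{Benes}): {\em every permutation of a $k\times k$ array can be obtained by permuting within rows, then within columns, and then within rows again.}

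\begin{lemma}\label{l:router}
There are constants $M\ge40$ and $\eps_0>0$ such that the following holds for large $h$. Let the vertices of an Eulerian digraph $G$ be partitioned into possibly empty layers $V_j$, $j\in\mathbb Z$, and put $A=\bigcup_{j<0}V_j$ and $Z=\bigcup_{j>M}V_j$. Call $v\in V_j$ {\em ordinary} if it has at least $h/10$ in-neighbors and at least $h/10$ out-neighbors in $V_{j-6}\cup\dots\cup V_{j+6}$. Suppose that:
\begin{itemize}
\item[(a)] no arc goes from $V_i$ to $V_j$ with $j>i+6$;
\item[(b)] $h\le|V_j|\le2h$ for $0\le j\le M$, and all but at most $\eps_0h^2$ pairs in $V_j\times V_{j+1}$ are arcs for $0\le j<M$;
\item[(c)] every vertex outside $A\cup Z$ is ordinary, or has at least $h/10$ in-neighbors in $Z$ (type I), or has at least $h/10$ out-neighbors in $A$ (type O).
\end{itemize}
Then $\nu(G)$ is at least the number $c$ of arcs from $Z$ to $A$.
\end{lemma}

\begin{proof}
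Take $\mu$ from Lemma \ref{l:link} with $\alpha=1/200$ and $l=40$. Put
$$\eps_0=\min\{\mu,10^{-6}\},\quad \kappa=\min\{\sqrt\mu/2,1/4000\},\quad T=\lceil8000/\kappa^2\rceil,\quad M=40(12T+3)+1,$$
and $k=\lfloor\kappa h\rfloor$. For $1\le s\le12T+2$, {\em stage $s$} consists of layers $40s,\dots,40s+40$, and its {\em band} consists of layers $40s+11,\dots,40s+30$.

For $0<j<M$, all but at most $h/200$ vertices of $V_j$ miss at most $h/1000$ of the possible arcs from $V_{j-1}$ and at most $h/1000$ of those to $V_{j+1}$. These vertices are ordinary, so a band has at most $h/10$ non-ordinary vertices. Choose $k$ such vertices, called {\em hubs}, in each of these layers.

\step{Step 1: the central wires.}
We build $k^2$ wires indexed by $Y=[k]^2$. In each stage, distribute $Y$ as evenly as possible among the ordinary vertices of the band, and call the vertex assigned to a wire its {\em port}. A band has at most $40h$ vertices, so each of its ordinary vertices receives at least $p=\lfloor k^2/40h\rfloor$ and at most $k$ wires. In stage $s$, wire $(a,b)$ is to visit, in order, the $a$th hub of layer $40s$, the $b$th hub of layer $40s+2$, the $a$th hub of layer $40s+4$, its port, and the $a$th hub of layer $40s+40$.

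Among layers $40s+5,\dots,40s+36$, one contains at least $h/130$ in-neighbors of the port and one contains at least $h/130$ out-neighbors. So each of the four connections is a request whose sets are consecutive layers, with the first and last restricted to the appropriate neighborhoods. All these sets have size at least $h/200$. There are $4k^2$ requests in a stage, and each vertex is an end of at most $2k$. Lemma \ref{l:link} serves them, and different stages use different arcs. Using the hubs as switches, the Slepian--Duguid theorem shows that each stage $s\ge2$ realizes $\Sym(Y)$ before its ports are reached. If $c\le k^2$, we are done by Lemma \ref{l:switch}.

\step{Step 2: the other wires.}
Let $G_1$ be $G$ without the arcs of the central wires. Obtain $G_2$ from $G_1$ by deleting each arc between two non-ordinary vertices of the same band whose tail has type I or whose head has type O.

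Let $S$ be a vertex set containing $A$ and disjoint from $Z$. Let $q$ count the vertices of type I inside $S$ and those of type O outside $S$. The central wires avoid $A\cup Z$, so at least $c+qh/10$ arcs of $G_1$ enter $S$. Since $G$ is Eulerian and we removed $k^2$ trails, at least $c+qh/10-k^2$ arcs of $G_1$ leave $S$. At most $qh/10$ of these are deleted in forming $G_2$. By Menger's theorem, $G_2$ has $c-k^2$ arc-disjoint paths from $A$ to $Z$. These are the other wires.

Fix such a wire and a band. Consider the first time the wire is above the band, and the last earlier time it is below. By (a), in between it has at least three consecutive vertices $x,y,z$, all in the band. One of them is ordinary, since otherwise $xy$ or $yz$ would have been deleted. Make it the port of the wire in this stage. The wire meets its ports in order. It also uses an arc inside the band at each port, so a vertex is the port of at most $80h$ non-central wires. We place a switch at each port, for all wires having this port.

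\step{Step 3: realizing all permutations.}
Call a set $P$ of non-central wires {\em admissible} in a stage if at most $p$ of them share any one port. The port switches then realize $\prod_{i\in P}(i\ \phi(i))$ for some injection $\phi:P\to Y$. In each stage other than the first and last, $\Sym(Y)$ is available both before and after the ports. By conjugation we may therefore take $\phi$ to be any injection.

Every permutation is a product of two involutions, so it suffices to realize an involution with $6T$ stages. Its transpositions inside $Y$ can be performed at the hubs. The others have one or two non-central elements, and we spend $3T$ stages on each kind. Group these stages into $T$ rounds of three consecutive stages, and assign the transpositions to rounds independently and uniformly. For a port in a given round, the expected number of transpositions of that round which involve a non-central wire with this port is at most $80h/T\le p/2$. By Chernoff's inequality and a union bound over $O(h)$ ports, there is an assignment in which all these numbers are at most $p$.

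In each round, the transpositions $(i\ y)$ with $y\in Y$ can now be performed in one stage. The transpositions $(i\ i')$ with $i,i'\notin Y$ can be performed in three stages as $(i\ y)(i'\ y)(i\ y)$, with a different $y\in Y$ for each. Thus all permutations of the $c$ wires are realized, and Lemma \ref{l:switch} applies.
\end{proof}

\section{Arc-disjoint cycles}

\noindent{\bf Proof of Theorem \ref{t:main}.}~
Suppose there are counterexamples with arbitrarily many vertices, and let $n_1$ be the order of one of them. Among Eulerian digraphs with $n\le n_1$ vertices and $\nu<B\sqrt{n/n_1}$, choose $G$ with the fewest vertices, and then with the fewest arcs. By \eqref{e:half}, $n>n_1/4$. We claim that
\begin{equation}\label{e:reduced}
\nu(G)<B,\qquad G\text{ is oriented},\qquad g(G)>\frac n{d+1/2},\qquad d(v)\ge \frac d4\ \text{ for all }v .
\end{equation}

The first assertion is clear. Deleting $k$ arc-disjoint cycles preserves the inequality $\nu<B\sqrt{n/n_1}$ if it lowers $B$ by at most $k$. By \eqref{e:drop}, this applies to a cycle of length at most $n/(d+1/2)$. As observed in \cite{HMSSY}, it also applies to the set of all $2$-cycles: if there are $k$ of them, then $m-k\le\binom n2$. Finally, suppose that $d(v)<d/4$. Lemma \ref{l:split} gives an Eulerian digraph $H$ on the other $n-1$ vertices with $\nu(H)\le\nu(G)$ and at least $d(n-1/2)\ge d\sqrt{n(n-1)}$ arcs. Then $B(H)\sqrt{n-1}\ge B(G)\sqrt n$, contrary to minimality.

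We thus have a sequence of Eulerian digraphs satisfying \eqref{e:reduced} with $n\to\infty$. All asymptotic notation refers to this sequence. By Theorem \ref{t:FKS}, or trivially if $g(G)=3$,
\begin{equation}\label{e:beta}
\beta=\beta(G)=O((d+1)^2).
\end{equation}
Fix a linear order $\prec$ of the vertices with exactly $\beta$ backward arcs. After passing to a subsequence, one of the following three cases holds. We derive a contradiction in each.

\subsection*{Case 1: $d$ is bounded}

By \eqref{e:beta} we may assume that $\beta$ is constant. Let $N=\nu(G)$, so $1\le N<B\le\beta$. Decompose $G$ into cycles and cut them just before each backward arc. This gives $\beta$ wires, each consisting of a backward arc followed by forward arcs. Let $X_v$ be the set of the $d(v)$ wires entering $v$. These sets define switches, ordered by $\prec$.

Divide the order into $R=12\beta2^\beta\beta!$ intervals of nearly equal size, called blocks. Each connected component of the hypergraph formed by the sets $X_v$ of a block has a set $W$ of wires and a corresponding set $U$ of vertices. Measure the span of an arc inside $U$ by the difference of the positions of its ends in $U$. The forward arcs inside $U$ have total span at most $|W||U|$, and those with a common tail have distinct spans. Only $|W|$ other arcs have their tail in $U$. As all degrees are at most $\beta$,
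$$\sum_{v\in U}\binom{d(v)+1}2\le|W||U|+\beta|W| .$$
Summing over all blocks and components gives $Nn<\Psi\le\sum|W||U|+R\beta^2$. For large $n$, it follows that at least $n/2\beta$ vertices lie in components with $|W|\ge N$. At least $R/4\beta$ blocks have such a component, so the same set $W$ occurs in $3\beta!$ blocks.

In each of these blocks, the permutations of $W$ that are realized include the identity and generate $\Sym(W)$. Multiplying a nonempty proper subset of $\Sym(W)$ by this set of permutations enlarges it. So there are three disjoint intervals $I_1\prec I_2\prec I_3$, each of which realizes $\Sym(W)$. Lemma \ref{l:switch} gives $|W|=N$. The other wires make up return trails for $W$, with no closed trail left over, since otherwise $\nu(G)>N$.

Suppose some $v\in I_2$ is entered both by a wire $i\in W$ and by a wire outside $W$. The latter lies on the return trail leading to some $i'\in W$. Use $I_1$ to send $i'$ to $i$, do nothing in $I_2$, and use $I_3$ to complete $N$ closed trails as in Lemma \ref{l:switch}. One of them enters $v$ twice and splits in two, a contradiction.

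Hence the set $U$ of vertices of $I_2$ entered by wires of $W$ is entered by no other wire. From each wire of $W$ take its first arc with head in $U$. As $N<\beta$, some cycle avoids these $N$ arcs. Every other arc with head in $U$ is a forward arc with tail in $U$, so this cycle misses $U$. After deleting it, Lemma \ref{l:switch} still applies to the subtrails formed by the arcs with head in $U$. This gives $N+1$ cycles, a contradiction.

\subsection*{Case 2: $d\to\infty$ and $d/n\to0$}

We first show that $G$ locally resembles the extremal example, and then find layers for Lemma \ref{l:router}.

\step{Claim 1.}
{\em $G$ has a spanning subgraph $J$ of forward arcs with in- and out-degrees at most $2d$, with $\sum_v|d^\pm_J(v)-d|=o(m)$, and with $o(nd^2)$ open corners.}

\begin{proof}
Let $L\to\infty$ slowly, and divide the order into intervals $I$ with $Ld\le|I|\le2Ld$. At most $\beta$ arcs enter an initial segment, and equally many leave it. So $O(d^2)$ arcs leave each $I$. Apply Lemma \ref{l:split} to $I$ and delete all $2$-cycles. We get an oriented Eulerian graph $H_I$ with $\nu(H_I)<B$, which differs from $G[I]$ in $O(d^2)$ arcs. If $L$ grows slowly enough, Theorem \ref{t:NY} gives $\nu^*(H_I)\le(1/2+o(1))d^2$.

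The union $H$ of the $H_I$ differs from $G$ in $o(m)$ arcs. If $H$ has $\omega$ open corners, summing Lemma \ref{l:frac}(ii) over the intervals gives
$$\sum_v d_H(v)^2+\omega\le(1+o(1))nd^2 .$$
Since $\sum_v d_H(v)=(1+o(1))nd$, both $\omega$ and $\sum_v(d_H(v)-d)^2$ are $o(nd^2)$. Delete from $H$ the arcs at vertices with $d_H(v)>2d$, and all arcs which are not forward arcs of $G$. This removes $o(m)$ arcs, each of which opens at most $4d$ corners of the remaining graph $J$.
\end{proof}

For a vertex $v$, list $v$ and its neighbors in $J$ as $\dots\prec x_{-1}\prec x_0=v\prec x_1\prec\cdots$. Given $\eta>0$, call $v$ {\em good} if $|d_J^\pm(v)-d|\le\eta d$ and all but at most $\eta d^2$ of the pairs $x_ix_j$ with $0<j-i\le d$ are arcs of $J$.

\step{Claim 2.}
{\em For some $\eta=o(1)$, all but $o(n)$ vertices are good.}

\begin{proof}
A missing pair on one side of $v$ is an open corner, so we need only consider pairs $x_{-i}x_j$ with $i,j\ge1$. By Claim 1, $J$ has $(1/2+o(1))nd^2$ transitive triangles. Take one, with middle vertex $v$, source $u=x_{-i}$ and sink $w=x_j$. Let $x$ be a list vertex between $u$ and $w$ which is not an in-neighbor of $w$ in $J$. If $v\prec x$, then $\{vx,vw\}$ is an open corner. If $x\prec v$, then either $\{uv,xv\}$ or $\{ux,uw\}$ is an open corner. Each open corner arises in this way $O(d)$ times. Hence the sum of $\max\{i+j-1-d_J^-(w),0\}$ over all the triangles is $o(nd^3)$. So is the sum of $|d^-_J(w)-d|$.

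It follows that all but $o(nd^2)$ triangles have $i+j\le(1+o(1))d$. There are only $(1/2+o(1))nd^2$ triples $(v,i,j)$ satisfying this inequality. Thus all but $o(nd^2)$ of them give triangles, and Markov's inequality proves the claim.
\end{proof}

We may assume that $\eta d\to\infty$. Call an arc $uw$ of $J$ {\em wide} if $u,w$ are good and $N(uw)=N^+_J(u)\cap N^-_J(w)$ has at least $(1-4\sqrt\eta)d$ vertices.

\step{Claim 3.}
{\em $G$ has a closed walk of length $t=(1+o(1))n/d$ in which, apart from $o(t)$ steps, all steps are wide arcs $e$ with pairwise disjoint sets $N(e)$.}

\begin{proof}
Let $v$ be good. All but $2\sqrt\eta\,d$ vertices of its list lie in at most $\sqrt\eta\,d$ missing pairs. By averaging, there is an integer $D\in[(1-\sqrt\eta)d,d]$ for which only $o(d)$ pairs $x_{j-D}x_j$ are missing. For each such pair with $0<j<D$, match the arc $x_{j-D}v$ with the arc $vx_j$. Extend these matchings to bijections between the arcs of $G$ entering and leaving each vertex. We obtain a permutation $\sigma$ of $E(G)$. Only $o(m)$ arcs of $J$ meet vertices which are not good. So for all but $o(m)$ arcs $uv$, the successor $\sigma(uv)=vw$ is such that $uw$ is wide.

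Start at a uniformly random arc, follow $\sigma$ for $2\lceil2n/d\rceil$ arcs, and group them into consecutive pairs. Replace each pair $uv,vw$ by $uw$ if $uw$ is wide. For some starting arc, this gives a walk $u_0u_1\dots$ of length at least $2n/d$ with $o(n/d)$ steps that are not wide. Let $S_i=N(u_iu_{i+1})$ for wide steps, and $S_i=\emptyset$ otherwise. These sets have total size more than $n$. Choose $a<b$ with $b-a$ minimal such that $S_a$ and $S_b$ share a vertex $x$. The sets $S_a,\dots,S_{b-1}$ are disjoint, so $b-a\le(1+o(1))n/d$. The closed walk $xu_{a+1}\dots u_bx$ has length at least $g(G)\ge(1-o(1))n/d$, as required.
\end{proof}

From now on, the steps of this walk other than the $o(t)$ excluded ones are called {\em proper}. Their sets $N(e)$ cover all but $o(n)$ vertices, and $g=g(G)=(1+o(1))t$.

For a vertex $w$, let $F_w$ be the set of arcs $uv$ with $\dist(u,w)\le1$ and $\dist(v,w)\ge g/2$. Every arc $uv$ belongs to $F_u$. For an out-corner $\{uv,uw\}$ we have $\dist(v,w)+\dist(w,v)\ge g$, so $uv\in F_w$ or $uw\in F_v$. Thus $\sum_w|F_w|\ge\Psi$, and we can fix $w$ with $|F_w|\ge B$. We will show that $\nu(G)\ge|F_w|$.

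Work in the component of $w$, which is strongly connected. Define the {\em level} of $v$ as $f(v)=-\dist(v,w)$, and let $L_i=f^{-1}(i)$. An arc raises the level by at most one, and $L_0,\dots,L_{1-g}$ are nonempty. As cuts are balanced, at most $|L_{i-1}||L_i|$ arcs go from $L_i$ to lower levels. Counting the arcs with tail in a nonempty $L_i$ therefore gives
$$|L_{i-1}|+|L_i|+|L_{i+1}|\ge d/4 .$$
Only $o(n)$ vertices are uncovered, so there are covered vertices at levels $-o(t)$ and $-(1+o(1))t$. Hence the closed walk lies in this component, and it climbs from level at most $-(1-o(1))t$ to level $-o(t)$. For all but $o(t)$ integers $i\in[-t,0]$ we may thus choose a proper step $e_i$ from level $i$ to level $i+1$. This accounts for all but $o(t)$ steps. Consequently the sets $N_i=N(e_i)\subseteq L_i\cup L_{i+1}$ cover all but $o(n)$ vertices, and $e_{i+1}$ immediately follows $e_i$ for all but $o(t)$ values of $i$.

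By averaging, there are $M+11$ consecutive levels strictly between $2-g/2$ and $-2$ whose steps $e_i$ exist and are consecutive, and which contain only $o(d)$ vertices outside $\bigcup N_i$. Shift $f$ and the indices so that these levels are $-10,\dots,M$. For these $i$, put the first half of $N_i$ under $\prec$ into layer $V_{2i}$ and the second half into $V_{2i+1}$. Put every other vertex $v$ into $V_{2f(v)}$. We check the conditions of Lemma \ref{l:router} with $h=d/3$.

The layer of $v$ is between $2f(v)-2$ and $2f(v)+1$, so an arc advances at most $5$ layers. This gives (a). Layers $-10,\dots,M+10$ contain only $o(d)$ vertices outside the sets $N_i$. The vertex between $e_i$ and $e_{i+1}$ is good, and $N_i$ and $N_{i+1}$ are its in- and out-neighborhood in $J$, up to $o(d)$ vertices. So these layers have size $(1/2+o(1))d$, and $o(d^2)$ arcs are missing between consecutive ones. This gives (b).

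For (c), let $v\in V_j$, $0\le j\le M$, have neither type I nor type O. Since $d(v)\ge3h/4$, it has at least $h/2$ in-neighbors and at least $h/2$ out-neighbors in $N_{-10}\cup\dots\cup N_M$. Let $y\in N_i$ be such an in-neighbor and $z\in N_{i'}$ such an out-neighbor. If $i'<i$, the steps of our walk complete $y\to v\to z$ to a closed walk of bounded length, contrary to $g\to\infty$. So $y$ is at most one layer above $z$. As $y$ is in a layer at least $j-5$ and $z$ in a layer at most $j+5$, both are within $6$ layers of $v$. Thus $v$ is ordinary.

All arcs of $F_w$ go from $Z$ to $A$. Hence $\nu(G)\ge|F_w|\ge B$, a contradiction.

\subsection*{Case 3: $d/n\to\delta\in(0,1/2]$}

Theorem \ref{t:NY} gives $\nu^*(G)\le B+o(n^2)$. So $\Delta=o(n^3)$, and Lemma \ref{l:frac}(iii) yields $\beta\le B+o(n^2)$.

Identify the vertices with $\mathbb Z_n$ in the order $\prec$. The {\em length} $|uv|\in\{1,\dots,n-1\}$ of a pair is $v-u$ modulo $n$. The total length of an Eulerian subgraph is $n$ times its number of backward arcs, which we call its {\em winding number}. In particular, every rotation of $\prec$ is also an optimal order.

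A {\em defect} is an arc of length at least $d+1/2$, or a non-arc of length less than $d+1/2$. Its weight is $\bigl||uv|-d-1/2\bigr|/n$. Let $\Sigma$ be the total weight of the defects. Then
$$\beta-d(d+\tfrac12)=\frac1n\sum_{uv\in E(G)}\bigl(|uv|-d-\tfrac12\bigr)=\Sigma-\sum_{i\ge1}\max\{d+\tfrac12-i,0\}\ge\Sigma-\frac{d^2}2,$$
that is,
\begin{equation}\label{e:slack}
\beta\ge B+\Sigma .
\end{equation}
Thus $\Sigma=o(n^2)$, and there are $o(n^2)$ defects. Define the {\em loss} of a closed trail as its winding number minus one. We will remove closed trails of total loss at most $\Sigma$, so that only short arcs remain and Lemma \ref{l:router} applies.

\step{Constants.}
Put $\delta_0=\delta$. Given $\delta_i$, let $k_i\ge3$ be the least integer with $1/k_i<\delta_i$, and put $\delta_{i+1}=2/k_i-\delta_i$. Then $0<\delta_{i+1}<1/k_i$, so $\delta_i\to0$. Fix $j$ with $c=\delta_j<\min\{\delta/2,1/(M+10)\}$. Choose $\eta>0$ small in terms of $c$ and $\eps_0$, and then $\eps>0$ small in terms of $\eta$.

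Call a defect {\em serious} if its weight is at least $\eta$. Let $X$ be the set of vertices lying in at least $\eps n/100$ serious defects, so $|X|=o(n)$. A pair of vertices outside $X$ is {\em short} if its length is at most $cn$. Short non-arcs are serious defects. At any moment, a short pair is {\em unavailable} if it is a non-arc or has been removed.

We use Lemma \ref{l:link} in the following form. Fix $\theta\in(0,c]$. A {\em demand} asks for a trail of available short arcs between two given vertices outside $X$, with a given total length in $[\theta n,2n]$ which is congruent to their difference.

\begin{itemize}
\item[$(*)$] There is $\mu(\theta)>0$ with the following property. Suppose there are at most $\mu(\theta)n^2$ demands and at most $\mu(\theta)n^2$ unavailable short pairs. Suppose that each end of a demand lies in at most $\theta n/100$ demands and at most $\theta n/20$ unavailable short pairs. Then the demands can be met by arc-disjoint trails, using each vertex at most $\theta n/50$ times.
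\end{itemize}
Indeed, divide the positions to be passed over by a demand into at least two consecutive intervals, with sizes between $\theta n/5$ and $\theta n/2$. Remove $X$ from them, and restrict the first and last to the available neighbors of the ends. Now apply Lemma \ref{l:link} with $h=\theta n$, $\alpha=1/10$ and $l=\lceil10/\theta\rceil$.

\step{Step 1: local triangles.}
Divide the circle into intervals with sizes between $2\eps n$ and $3\eps n$. By a random rotation we can ensure that at least half of the arcs $uv$ of $G-X$ with $|vu|\le\eps n$ are backward arcs inside an interval. Call an arc $uv$ of $G-X$ {\em local} if $|vu|\le\eps n$ or it is a backward arc inside an interval. Let $b$ be the number of local arcs. Let $\gamma$ be the number of nonadjacent pairs lying in a common interval and outside $X$.

Take a maximal family of arc-disjoint directed triangles of $G-X$, each inside an interval. Greedy coloring divides it into at most $5\eps n$ classes of vertex-disjoint triangles. Remove from $G$ the triangles in the $\lfloor\eps n/100\rfloor$ largest classes, and let $t$ be their number. The whole family has at most $1000t$ members. Each triangle contains a defect, so $t=o(n^2)$.

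The order on each interval $I$ is optimal for the original graph $G[I]$, so $b\le2\sum_I\beta(G[I])$. Deleting $X$ and the arcs of the whole family from $G[I]$ leaves girth at least $4$. Hence Theorem \ref{t:FKS} gives an absolute constant $C$ such that
\begin{equation}\label{e:local}
b\le C(\gamma+t+\eps n|X|).
\end{equation}
A local arc and its reverse, which is a non-arc, are defects of total weight at least $1-6\eps$. Each of the $\gamma$ nonadjacent pairs gives another serious defect. A further $\eps n|X|/200$ or more serious defects meet $X$. By \eqref{e:local} and the choice of $\eps$,
\begin{equation}\label{e:budget}
\Sigma\ge(1-6\eps)b+\eta\gamma+\eta\eps n|X|/200\ge b-t+3\eps^2n|X| .
\end{equation}

\step{Step 2: arcs at $X$.}
There are now $o(n^2)$ unavailable short pairs. So we can choose a set of $n-o(n)$ {\em clean} vertices outside $X$, each lying in $o(n)$ such pairs. For $v\in X$, rotate the order so that $v$ is first, and list its out-neighbors $y_1,y_2,\dots$ and its in-neighbors $x_1,x_2,\dots$ in order. Then $y_i$ precedes $x_i$, since otherwise moving $v$ to just after $x_i$ would improve the order. Let $s=\lceil\eps^2n\rceil$. Whenever $y_i$ and $x_{i+s}$ exist and are clean, demand a trail from $y_i$ to $x_{i+s}$ of length $|y_ix_{i+s}|$. Together with $x_{i+s}\to v\to y_i$, it forms a closed trail of loss zero.

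Each vertex lies in $o(n)$ demands, so $(*)$ applies with $\theta=\eps^2$. Remove the resulting closed trails. At most $3\eps^2n|X|$ arcs meeting $X$ remain.

\step{Step 3: very long arcs.}
Consider the remaining arcs $uv$ of $G-X$ which are not local and have length more than $(1-c)n$. For each, demand a trail from $v$ to $u$ of length $|vu|>\eps n$. These arcs are serious defects, so a vertex lies in at most $\eps n/100$ demands. It lies in at most $\eps n/100+\eps n/50+\eps^2n/25\le\eps n/20$ unavailable short pairs. Apply $(*)$ with $\theta=\eps$ and remove the resulting closed trails, which have loss zero. There are still only $o(n^2)$ unavailable short pairs.

\step{Step 4: all other arcs which are not short.}
We use a difference construction of Skolem type. Let $n'=n-|X|$, fix $i<j$, and write $k=k_i$. The interval $(\delta_{i+1}n,\delta_in)$ has midpoint $n/k$. So all but $o(n)$ of its integers can be covered by $k$ disjoint subintervals, each of the same odd size $2r+1$, whose midpoints sum to $n'$.

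There are $k$ permutations of $\{-r,\dots,r\}$ with pointwise sum zero. To see this, combine pairs $z\mapsto(z,-z)$ with, for odd $k$, the triple
$$z\mapsto\begin{cases}(z,\ z+r,\ -2z-r)&\text{if }z\le0,\\ (z,\ z-r-1,\ r+1-2z)&\text{if }z>0.\end{cases}$$
Hence the union of the $k$ subintervals splits into $k$-tuples with sum $n'$. Number the vertices outside $X$ cyclically by $\mathbb Z_{n'}$. Each tuple and each starting vertex define a {\em template}, a cycle of pairs whose successive differences are the entries of the tuple. Do this for all $i<j$.

Every template has length $n$. No two share a pair, and none contains a short pair or an arc removed earlier. At each vertex outside $X$, the template pairs agree with the pairs of length in $(cn,d+1/2)$, apart from $o(n)$ exceptions. We make three kinds of demands.
\begin{itemize}
\item For each template pair $uv$ which is not an arc, demand a trail from $u$ to $v$ of length $|uv|$. Every template then becomes a closed trail of loss zero.
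\item For each remaining arc $uv$ of $G-X$ which is not short, not local and not in a template, demand a trail from $v$ to $u$ of length $|vu|\ge cn$. Again the loss is zero.
\item The remaining arcs at $X$ split into closed trails, and trails with distinct ends outside $X$ and interior in $X$. Close each trail of the second kind, and each remaining local arc, by a demand of length in $[cn,2n]$. Here a trail with $l$ arcs has length less than $ln$, so it causes loss at most $l$.
\end{itemize}
A vertex outside $X$ lies in at most $4\eta n+O(1)$ defects which are not serious, and therefore in at most $5\eta n$ demands. So $(*)$ applies with $\theta=c$. Remove all these closed trails.

The loss of a triangle in Step 1 is one less than its number of local arcs. Thus the total loss in all four steps is at most $b-t+3\eps^2n|X|$, which is at most $\Sigma$ by \eqref{e:budget}.

\step{Step 5: the short arcs.}
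What remains is an Eulerian digraph $G'$ on the vertices outside $X$, and all its arcs are short. There are $O(\eta n^2/c)$ unavailable short pairs, and at most $cn/10$ at any vertex. Cut the order into consecutive intervals of $\lfloor cn/2\rfloor$ positions, the last possibly shorter. Remove $X$ from them, and call them $V_{-3},V_{-2},\dots$. By the choice of $c$ and $\eta$, Lemma \ref{l:router} applies with $h=cn/3$, every vertex of $V_0\cup\dots\cup V_M$ being ordinary. All backward arcs of $G'$ go from $Z$ to $A$. So $\nu(G')$ is at least the winding number of $G'$.

Winding numbers are additive, and that of $G$ is $\beta$. Counting the removed trails as well, we get $\nu(G)\ge\beta-\Sigma\ge B$ by \eqref{e:slack}. This contradiction completes the proof of Theorem \ref{t:main}.\qed

\medskip

\noindent{\bf Proof of Corollary \ref{c:girth}.}~
The girth bound was proved in Section 2. For the second assertion we follow \cite{HMSSY}. Take $\nu=\nu(G)$ arc-disjoint cycles. While some vertex lies in at least one but fewer than $\nu/n$ of them, discard those through it. Fewer than $\nu$ cycles are discarded. The union of the rest is Eulerian and has minimum degree at least $\nu/n\ge m^2/2n^3$.\qed

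\section{Concluding remarks}

Theorem \ref{t:main} has a consequence for tournaments. If two tournaments on the same $n$ vertices have the same out-degrees, the arcs of the first which are reversed in the second form an Eulerian digraph $G$. By induction along a chord, a cycle of length $l$ in a tournament can be reversed by $l-2$ reversals of directed triangles. So for $n\ge n_0$ one can pass between the two tournaments with at most
$$m-2\nu(G)\le d(n-1-d)\le(n-1)^2/4$$
triangle reversals. This is the conjectured diameter of the interchange graph of regular tournaments. Akin \cite{Akin} discusses this conjecture and its relation to that of \cite{AMM}.

Lemma \ref{l:frac} says more about bipartite digraphs, in which every corner is open. If the parts have sizes $a$ and $b$, it gives $\nu^*(G)\ge\frac1n\sum_vd(v)^2\ge m^2/4ab$. By Theorem \ref{t:NY}, every Eulerian orientation of $K_{a,b}$ therefore has $ab/4-o(n^2)$ arc-disjoint cycles, and all but $o(n^2)$ of these must have length $4$. This is an asymptotic form of the conjecture of Brualdi and Shen \cite{BS} that such an orientation decomposes into $4$-cycles. Yuster \cite{Yuster} had obtained the constant $1/(4+\sqrt8)$ in place of $1/4$.

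We have not proved Theorem \ref{t:main} for $n<n_0$, and our argument gives no useful value of $n_0$. For small $n$ we have only Theorem \ref{t:frac} and the bound \eqref{e:half}. We expect that there are no exceptions at all. A proof would settle the finitely many remaining cases of the Alon--McDiarmid--Molloy conjecture.

\end{document}
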